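\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cT}{{\cal T}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\prf}{\noindent{\bf Proof}\ }

\begin{document}
\title{Constructive $\phi^4$ field theory without a small coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the small coupling hypothesis from the Magnen--Rivasseau construction of $\phi^4_4$ in a renormalization group slice. In the whole cut plane of the coupling constant, the infinite volume pressure and connected functions are analytic and uniformly Borel summable, and the connected functions have tree decay. The pressure and the two point function are given by Stieltjes functions, so that Pad\'e approximants converge at every coupling. We also continue the Borel transforms to the whole plane cut from the instanton singularity, both for this model and for $\phi^4_2$ without cutoffs.
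\end{abstract}

\section{Introduction}

A constructive expansion usually converges because some parameter is small. The restriction may reflect a phase transition, or it may belong only to the method. To decide, one has to know where the partition function vanishes, uniformly in the volume.

Magnen and Rivasseau \cite{MR} built the $\phi^4_4$ model in a renormalization group (RG) slice with their loop vertex expansion. For a small coupling $\lambda$ they obtained Borel summability, uniformly in the slice, and tree decay of the connected functions. Later forms of that expansion converge in a small cardioid, for matrix models \cite{GK} and for $\phi^4_2$ in a unit volume \cite{RW,R1}. A variational form \cite{Saz,R2} addresses large couplings in the quartic matrix model, which has no space variable.

Much more is known for a single anharmonic oscillator. Loeffel, Martin, Simon and Wightman \cite{LMSW} showed that its energy levels are analytic in the cut plane and that their Pad\'e approximants converge. The proof follows the zeros of solutions of an ordinary differential equation, and Simon \cite{Sim} records that no rigorous Pad\'e result is known for more than one degree of freedom. In field theory, analyticity of the vacuum energy in the cut plane was asserted by Efimov \cite{Ef} for non-local and local $\phi^4$ models. We have not checked that argument and make no use of it.

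In this paper we prove the Stieltjes property in any number of degrees of freedom, and we extend the analyticity, summability and decay theorems of \cite{MR} to every $\lambda\notin(-\infty,0]$. We keep the starting point of \cite{MR}: an imaginary intermediate field cannot spoil the norm bound on a resolvent. But instead of expanding the loop vertices, we switch the interaction on gradually and turn them into a drift for the intermediate field. This drift is an average of resolvents, so its real part is positive, and it pushes the field away from the singularities. Thus the interacting propagator is an average of resolvents with respect to a \emph{probability} measure, however large the coupling.

The passage from a weight to a drift is the Cole--Hopf transformation, familiar from the Polchinski equation \cite{BBD}. Replacing a complex weight by a diffusion in complex space recalls the complex Langevin method \cite{Par}, and the preservation of half-planes is a theme of Lee--Yang theory \cite{LS}. What we add is that for the intermediate field the drift has a sign, and that this sign is preserved by the flow.

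We then turn to the Borel plane. Rigorous forms of the Lipatov argument \cite{Sp,Br,MR85} identify the radius of convergence of the Borel transform with the instanton action, and Borel summability \cite{EMS} gives a continuation along the positive axis. The conformal mapping method used in numerical work \cite{LZ,SSV} assumes more, namely analyticity in the entire cut plane. We prove this in infinite volume, for the slice model and for $\phi^4_2$.

Apart from classical theorems, the only result we import is the tree decay of \cite{MR} at small positive coupling. It is used in section \ref{secdecay} only.

\section{The partition function in the cut plane}\label{seccut}

Fix $M>1$ and a mass $m\ge0$. The covariance of the slice $j\ge 0$ is
\begin{equation}
C_j(x)=M^{2j}C(M^jx),\qquad
C(x)=\int_1^{M^2}e^{-\alpha\mu^2-x^2/4\alpha}\,\frac{d\alpha}{\alpha^2},
\qquad \mu=mM^{-j}.
\end{equation}
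Rescaling leaves $\lambda$ unchanged. It multiplies the pressure by $M^{4j}$ and the $2p$ point function by $M^{2pj}$. We therefore work with $C$ unless otherwise stated. Large and small constants are called $K$ and $c$. Up to the end of section \ref{secdecay} they are independent of $j$, of the volume and of the external points.

For a cube $\Lambda\subset\R^4$ centered at the origin and $\lambda>0$ put
$$V_\Lambda=\int_\Lambda\phi^4(x)\,d^4x,\qquad
Z_\Lambda(\lambda)=\int d\mu_C(\phi)\,e^{-\lambda V_\Lambda},$$
and let $S^c_\Lambda(x_1,\dots,x_{2p})$ be the connected functions. We write
$$\cD=\C\setminus(-\infty,0],\qquad
\Sigma_\theta=\{\lambda\ne0:|\arg\lambda|\le\theta\},\qquad
\gamma=\cos(\tfrac12\arg\lambda).$$

\medskip
\noindent{\bf Definition}\ {\it A {\bf Stieltjes function} is a function on $\cD$ of the form
$$f(\lambda)=\int_{[0,\infty)}\frac{d\nu(u)}{1+\lambda u},$$
with $\nu$ a finite positive measure. Its mass is $\nu([0,\infty))$.}
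\medskip

Since $|1+\lambda u|\ge\gamma(1+|\lambda|u)$, such a function is bounded by its mass divided by $\gamma$. By Helly's theorem, the Stieltjes functions of mass at most $K$ form a compact set for locally uniform convergence on $\cD$.

\begin{theorem}\label{thmfinite}
$Z_\Lambda$ extends analytically to $\cD$ and has no zero there. The functions $-\partial_\lambda\log Z_\Lambda/|\Lambda|$ and $-\log Z_\Lambda/(\lambda|\Lambda|)$ are Stieltjes functions of mass $3C(0)^2$. Every finite sum $\sum_{k,l}c_kc_lS^c_\Lambda(x_k,x_l)$ with real $c_k$ is also a Stieltjes function. All the connected functions are analytic in $\cD$, and
\begin{equation}\label{apriori}
|S^c_\Lambda(x_1,\dots,x_{2p})|\le(2p)!\,K^p\gamma^{-p}\min(1,|\lambda|\gamma^{-2})^{p-1}.
\end{equation}
\end{theorem}

The proof takes place in finite dimension. Let ${\rm Sym}$ be the space of real symmetric $n\times n$ matrices, with scalar product $(X,Y)=\Tr\,XY$.

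\medskip
\noindent{\bf Definition}\ {\it A quartic form on $\R^n$ is {\bf repulsive} if it can be written as
$$V(\xi)=(\xi\xi^T,\cT(\xi\xi^T)),$$
where $\cT$ is a symmetric non-negative operator on ${\rm Sym}$ which also maps non-negative matrices to non-negative matrices.}
\medskip

The basic example is $V(\xi)=\sum_xw_x(e_x\cdot\xi)^4$ with $w_x\ge0$ and $e_x\in\R^n$, for which $\cT X=\sum_xw_x(e_x\cdot Xe_x)\,e_xe_x^T$.

Fix a repulsive $V$ and a number $\kappa>0$ such that $V(\xi)\le\kappa|\xi|^4$. We extend $\cT$ linearly, and the scalar products bilinearly, to complex arguments. The symbol $|\cdot|$ is the Hermitian norm. For $J\in\C^n$, $s\ge0$ and a complex symmetric matrix $A$ with $\re A>0$, put
\begin{equation}\label{defF}
F(s,A;J)=\int_{\R^n}e^{-\frac12\xi\cdot A\xi+J\cdot\xi-sV(\xi)}\,d\xi .
\end{equation}
At $s=0$ the normalized moments $\langle\xi\xi^T\rangle$ and $\langle\xi\rangle$ of this integral are
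$$G_0(A)=A^{-1}+\chi_0\chi_0^T,\qquad \chi_0(A)=A^{-1}J .$$

\begin{lemma}\label{key}
Let $a>0$. Put $b=0$ if $|J|^2\le a$, and $b=4\kappa|J|^2/a^2$ otherwise. Let $\Omega_s=\{A:\re A>a+bs\}$. Then $F(s,A;J)\ne0$ for all $s\ge0$ and $A\in\Omega_s$. Moreover the pair $(\langle\xi\xi^T\rangle,\langle\xi\rangle)$ of normalized moments lies in the closed convex hull $\cC$ of the values of $(G_0,\chi_0)$ on $\Omega_0$.
\end{lemma}

\prf
\emph{The sign of the drift.} Let $A\in\Omega_0$ and $R=A^{-1}$. Then $\|R\|\le1/a$, so $\cC$ is compact and $|\chi|\le|J|/a$ for $(G,\chi)\in\cC$. Since $R$ is symmetric, $\re R=\frac12(R+R^*)=R^*(\re A)R$. Hence for real $v$
$$v\cdot(\re R)v\ge a|Rv|^2,\qquad |v\cdot\chi_0|^2=|Rv\cdot J|^2\le|J|^2|Rv|^2 .$$
If $|J|^2\le a$, this gives $\re G_0\ge0$. In all cases $\re G_0\ge-yy^T$ with $y={\rm Im}\,\chi_0$, and the Schwarz inequality for $\cT$ gives
$$v\cdot\cT(yy^T)v\le\sqrt{V(v)V(y)}\le\kappa|v|^2|y|^2 .$$
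Since $\cT$ preserves the order of matrices, convexity yields
\begin{equation}\label{sign}
4\,\re\cT G\ge-b\qquad\hbox{for all }(G,\chi)\in\cC .
\end{equation}

\emph{The flow.} Write $\cT=\sum_\alpha Q_\alpha(Q_\alpha,\cdot)$ with $Q_\alpha\in{\rm Sym}$. Let $\partial_\alpha$ be the derivative with respect to $A$ in the direction $Q_\alpha$, and put $\cL=-4\sum_\alpha\partial_\alpha^2$. Then $F$ and its unnormalized moments solve $\partial_sF=\cL F$. On analytic functions $\cL$ is a heat operator in the imaginary directions, with semigroup
$$e^{s\cL}f(A)=\E f(A+i\sqrt{8s}\,\sigma),\qquad\sigma=\sum_\alpha\sigma_\alpha Q_\alpha .$$
The $\sigma_\alpha$ are independent standard Gaussian variables, and $\sigma$ is the intermediate field.

Fix $s_0>0$ and a step $\delta=s_0/N$. Starting from $h_0=(G_0,\chi_0)$, define $h_k=(G_k,\chi_k)$ by
\begin{equation}\label{scheme}
h_{k+1}(A)=\E\,h_k\big(A+4\delta\,\cT G_k(A)+i\sqrt{8\delta}\,\sigma\big).
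\end{equation}
We claim that $h_k$ is an analytic map from $\Omega_{k\delta}$ to $\cC$. Assume this for $k$, and let $A\in\Omega_{(k+1)\delta}$. By (\ref{sign}) the argument of $h_k$ in (\ref{scheme}) lies in $\Omega_{k\delta}$. An average of points of $\cC$ lies in $\cC$, so the claim follows for $k+1$.

For $\eta>0$ put $\Omega^\eta=\{\re A>a+bs_0+\eta\}$. By Cauchy's estimates each derivative of $h_k$ is bounded on $\Omega^\eta$, uniformly in $k\le N$ and in $N$. Taylor's formula then gives, uniformly on $\Omega^{2\eta}$,
$$h_{k+1}-h_k=\delta\Big(\cL h_k+4\sum_\alpha(Q_\alpha,G_k)\,\partial_\alpha h_k\Big)+O(\delta^{3/2}).$$
Interpolate linearly in $s=k\delta$ and let $N\to\infty$. By Ascoli's theorem a subsequence converges locally uniformly on $[0,s_0]\times\Omega_{s_0}$, together with all its $A$ derivatives. The limit $h=(G,\chi)$ is analytic in $A$, takes its values in $\cC$, and solves
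\begin{equation}\label{burgers}
\partial_sh=\cL h+4\sum_\alpha(Q_\alpha,G)\,\partial_\alpha h,\qquad h|_{s=0}=h_0 .
\end{equation}

\emph{Identification.} Put $w_\alpha=\partial_\alpha F+\frac12(Q_\alpha,G)F$. From (\ref{burgers}) and the Leibniz rule,
\begin{equation}\label{product}
(\partial_s-\cL)(hF)=8\sum_\alpha w_\alpha\,\partial_\alpha h .
\end{equation}
In particular $(\partial_s-\cL)w_\beta=4\sum_\alpha w_\alpha(Q_\beta,\partial_\alpha G)$, and $w=0$ at $s=0$. All these functions and their $A$ derivatives are bounded on $[0,s_0]\times\Omega^\eta$, and $\Omega^\eta$ is invariant under imaginary translations. Duhamel's formula gives
$$\sup_{\Omega^\eta}|w(s)|\le{\rm const}\int_0^s\sup_{\Omega^\eta}|w(r)|\,dr,$$
so $w=0$. By (\ref{product}), $hF$ is now a bounded solution of the heat equation. It has the same initial value as the pair of unnormalized moments of (\ref{defF}), hence coincides with it.

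It follows that $dF=-\frac12(dA,G)F$ on the convex set $\Omega_{s_0}$. Thus $F(s_0,\cdot\,;J)$ vanishes either everywhere or nowhere on that set. The first case is impossible, because $t^{n/2}F(s_0,t{\bf 1};J)\to(2\pi)^{n/2}$ as $t\to+\infty$.
\qed

\medskip
Now let $\xi$ be a standard Gaussian vector and put $Z(\lambda,J)=\E\,e^{J\cdot\xi-\lambda V(\xi)}$. Normalized expectations at $J=0$ are written $\langle\cdot\rangle_\lambda$.

\begin{lemma}\label{finitedim}
$Z$ extends analytically to $\cD\times\C^n$. It does not vanish when
$$|J|^2<\rho^2:=\max\Big(\gamma,\frac{\gamma^3}{32\kappa|\lambda|}\Big),$$
and there $|\log(Z(\lambda,J)/Z(\lambda,0))|\le|J|^2/\gamma$. For real $v$, $\langle(v\cdot\xi)^2\rangle_\lambda$ is a Stieltjes function of mass $|v|^2$. The function $-\partial_\lambda\log Z(\lambda,0)$ is a Stieltjes function of mass $\E V$.
\end{lemma}

\prf
For $s,t>0$ a rescaling of $\xi$ gives
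\begin{equation}\label{scaling}
Z(s/t^2,J)=(t/2\pi)^{n/2}F(s,t{\bf 1};t^{1/2}J).
\end{equation}
The choice $s=1$, $t=\lambda^{-1/2}$ defines the continuation to $\cD$. Then (\ref{scaling}) holds for all $s>0$ and $\re t>0$.

Take $s=|\lambda|$ and $t=e^{-i(\arg\lambda)/2}$, so that $\re t=\gamma$. If $|J|^2<\gamma$, apply Lemma \ref{key} with $a=\max(|J|^2,\gamma/2)$ and $b=0$. If $|J|^2<\gamma^3/(32\kappa|\lambda|)$, apply it with $a=\gamma/2$, for which $bs<\gamma/2$. In both cases $t{\bf 1}\in\Omega_s$. Hence $Z\ne0$ and $|\nabla_J\log Z|\le2|J|/\gamma$, which we integrate along the segment from $0$ to $J$.

Next take $J=0$ and $s=1$, and put $g(t)=t^{-1}\langle(v\cdot\xi)^2\rangle_{1/t^2}$. This is the normalized moment of $(v\cdot\xi)^2$ in $F(1,t{\bf 1};0)$. Since $\re G\ge0$ on $\cC$ and $a$ is arbitrary, $\re g\ge0$ on the half-plane $\re t>0$. Also $tg(t)\to|v|^2$ as $t\to+\infty$. By the Herglotz--Nevanlinna theorem
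$$g(t)=\int_\R\frac{d\varpi(y)}{t+iy}$$
for a positive measure $\varpi$ of mass $|v|^2$. For $t>0$ the function $g$ is real. Taking real parts we get $tg(t)=\int d\varpi(y)/(1+\lambda y^2)$, which is the required representation.

Summing over a basis, $\langle|\xi|^2\rangle_\lambda=\int d\nu(u)/(1+\lambda u)$ with $\nu$ of mass $n$. For $\lambda>0$, integration by parts gives $\langle|\xi|^2\rangle_\lambda+4\lambda\langle V\rangle_\lambda=n$. Therefore
\begin{equation}\label{thorin}
-\partial_\lambda\log Z(\lambda,0)=\langle V\rangle_\lambda=\frac14\int\frac{u\,d\nu(u)}{1+\lambda u}.
\end{equation}
Letting $\lambda\downarrow0$ shows that $u\,d\nu/4$ has mass $\E V$.
\qed

\medskip
\noindent{\bf Proof of Theorem \ref{thmfinite}}\
Replace $V_\Lambda$ by a Riemann sum $\sum_xw_x\phi^4(x)$ of mesh at most $1$. At the points of the sum and at the external points, write $\phi(x)=e_x\cdot\xi$ with $e_x\cdot e_y=C(x-y)$. The interaction is repulsive. By Schur's test we may take
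$$\kappa=C(0)\sup_x\sum_yw_y|C(x-y)|\le K .$$
Put $J=\sum_{k=1}^{2p}z_ke_{x_k}$ in Lemma \ref{finitedim}, and use Cauchy's estimate on the polydisk $|z_k|<\rho/(2p\sqrt{C(0)})$. The connected function is bounded by $(2p)^{2p}C(0)^p\gamma^{-1}\rho^{2-2p}$, which gives (\ref{apriori}).

As the mesh tends to zero, the Riemann sums converge to $V_\Lambda$ in every $L^r(d\mu_C)$ with $r<\infty$. So all the quantities considered converge for $\lambda>0$. Vitali's theorem and the compactness of Stieltjes functions carry the conclusions to the limit. In particular $f=-\partial_\lambda\log Z_\Lambda$ is a Stieltjes function of mass $f(0^+)=\E V_\Lambda$, and $Z_\Lambda=\exp(-\int_0^\lambda f)$ has no zero. Finally $-\lambda^{-1}\log Z_\Lambda=\int_0^1f(s\lambda)\,ds$ is a Stieltjes function of the same mass.
\qed

\medskip
In the language of probability, $V_\Lambda$ is a generalized gamma convolution \cite{Bon}. In particular its law is infinitely divisible.

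\section{Uniform Borel and Pad\'e summability}\label{secsum}

The Borel transform of a formal series $\sum a_n\lambda^n$ is $\sum a_n\tau^n/n!$.

\begin{theorem}\label{thmborel}
Let $f_\Lambda$ be $-\log Z_\Lambda/(\lambda|\Lambda|)$ or $S^c_\Lambda(x_1,\dots,x_{2p})$. As $\Lambda\to\R^4$, $f_\Lambda$ converges locally uniformly on $\cD$ to an analytic function $f$. Let $\sum a_n\lambda^n$ be its Feynman series. For every $\theta<\pi$,
\begin{equation}\label{remainder}
\Big|f(\lambda)-\sum_{n<r}a_n\lambda^n\Big|\le K_{\theta,p}\,K_\theta^r\,r!\,|\lambda|^r,
\qquad\lambda\in\Sigma_\theta,\quad r\ge0 .
\end{equation}
The Borel transform $B$ is analytic near $0$ and in the half-plane $\re\tau>0$. It is bounded on the closed subsectors of that half-plane. For every $\lambda\in\cD$,
\begin{equation}\label{laplace}
f(\lambda)=\frac1\lambda\int_0^{\infty e^{i(\arg\lambda)/2}}e^{-\tau/\lambda}B(\tau)\,d\tau .
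\end{equation}
\end{theorem}

\prf
In a connected graph we integrate the vertices along a spanning tree, and bound the other lines by $C(0)$. When there are external points we use a forest rooted at them. Counting Wick contractions, the coefficients of $f_\Lambda$ obey $|a_n(\Lambda)|\le K_pK^nn!$. They tend to $a_n$ by dominated convergence. Hence the Borel transforms $B_\Lambda$ are uniformly bounded on a fixed disk, and converge there to $B$.

Fix $\Lambda$ for the moment, and let $O$ be a product of fields. For $\re\lambda>0$ the Taylor remainder of order $r$ of $\E[Oe^{-\lambda V_\Lambda}]$ is at most
$$|\lambda|^r\,\E[|O|V_\Lambda^r]/r!\le K_{\Lambda,O}^{r+1}\,r!\,|\lambda|^r .$$
By the Nevanlinna--Sokal theorem \cite{Sok}, this function is the Borel sum of its series for small $\lambda>0$. Borel summation commutes with products and with substitution into convergent power series \cite[Chapter 5]{MS}. So $B_\Lambda$ continues along the positive axis, and (\ref{laplace}) holds for $f_\Lambda$ and $B_\Lambda$ on an interval $0<\lambda<\lambda_\Lambda$.

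To remove the dependence on $\Lambda$, consider
$$\tilde B_\Lambda(\tau)=\frac1{2\pi i}\int_\Gamma e^zf_\Lambda(\tau/z)\,\frac{dz}z .$$
The contour $\Gamma$ is oriented upwards. It consists of the rays $\arg z=\pm\beta$, $|z|\ge1$, with $\pi/2<\beta<\pi$, joined by the unit arc through $1$. We may take $\beta$ close to $\pi/2$. Theorem \ref{thmfinite} then shows that $\tilde B_\Lambda$ is analytic for $\re\tau>0$ and bounded on closed subsectors, uniformly in $\Lambda$. For $\lambda>0$ and $0<\epsilon<1/\lambda$, put $z=\tau v$ and move the $v$ contour to $\epsilon\Gamma$. This gives
$$\int_0^\infty e^{-\tau/\lambda}\tilde B_\Lambda(\tau)\,d\tau
=\frac1{2\pi i}\int_{\epsilon\Gamma}\frac{f_\Lambda(1/v)\,dv}{v(\lambda^{-1}-v)}=\lambda f_\Lambda(\lambda),$$
where the last contour is closed to the right. Uniqueness of the Laplace transform implies $\tilde B_\Lambda=B_\Lambda$.

Rotating the ray of integration, we obtain (\ref{laplace}) for $f_\Lambda$ on all of $\cD$. By Vitali's theorem $B_\Lambda$ converges in the half-plane. Dominated convergence gives the limit $f$ and formula (\ref{laplace}).

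Finally $B$ is bounded on a neighborhood of fixed width $c_\theta$ of the sector $|\arg\tau|\le\theta/2$. By Cauchy's estimates, its Taylor remainder of order $r$ is at most $K_{\theta,p}(|\tau|/c_\theta)^r$ in that sector. Inserting this in (\ref{laplace}) proves (\ref{remainder}).
\qed

\medskip
We call $P=\lim\log Z_\Lambda/|\Lambda|$ the pressure and $S^c$ the limits of the connected functions. The Pad\'e approximant of a series with numerator of degree at most $k$ and denominator of degree at most $n$ is written $[k/n]$.

\begin{theorem}\label{thmpade}
Let $f$ be $-P/\lambda$, or $-P'$, or a finite sum $\sum c_kc_lS^c(x_k,x_l)$ with real $c_k$ and $\sum|c_k|\le1$. Then $f$ is a Stieltjes function. The approximants $[n-1/n]$ and $[n/n]$ of its Feynman series converge to $f$ locally uniformly on $\cD$. For every $\lambda>0$ the first sequence increases, the second decreases, and
\begin{equation}\label{rate}
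0\le f(\lambda)-[n-1/n](\lambda)\le K\Big(1+\frac c{\sqrt{\lambda n}}\Big)^{-2n}.
\end{equation}
\end{theorem}

\prf
The Stieltjes property passes to the limit. Let $\nu$ be the measure of $f$. By induction and monotone convergence, the asymptotic expansion at $\lambda\downarrow0$ identifies the moments of $\nu$ with the numbers $(-1)^na_n$. These are at most $K^{n+1}n!$. Thus $\int e^{\eta u}d\nu\le K$ for some $\eta>0$ independent of $j$, and the moment problem is determinate.

For a determinate problem, the stated convergence and monotonicity are the theorem of Stieltjes. Moreover $[n-1/n](\lambda)$ is the $n$ point Gauss quadrature of $1/(1+\lambda u)$ for $\nu$ \cite[Chapter 5]{BG}. If $\nu$ has at most $n$ points in its support, this approximant is exact.

Let $q$ be a real polynomial of degree $n$ with $q(-1/\lambda)=1$. Then $(1-q^2)/(1+\lambda u)$ is a polynomial of degree $2n-1$, which the quadrature integrates exactly. It lies below $1/(1+\lambda u)$ for $u\ge0$. Hence $f-[n-1/n]\le\int q^2d\nu$. With $T_n$ the Chebyshev polynomial, choose
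$$q(u)=\frac{T_n(1-2u/L)}{T_n(1+2/(\lambda L))},\qquad L=8n/\eta .$$
For $u\ge0$ the square of the numerator is at most $\max(1,4u/L)^{2n}\le e^{\eta u}$. For the denominator use $T_n(1+x)\ge\frac12(1+\sqrt{2x})^n$. This proves (\ref{rate}).
\qed

\medskip
So at any fixed $\lambda>0$ and for large $n$, the graphs of order at most $2n$ determine the pressure of slice $j$ up to an error $K\lambda M^{4j}e^{-c\sqrt{n/\lambda}}$.

\section{Decay of the connected functions}\label{secdecay}

Let $d=d(x_1,\dots,x_{2p})$ be the minimal length of a tree joining the external points. We state the result in the original variables of slice $j$.

\begin{theorem}\label{thmdecay}
For every $\theta<\pi$ there are constants $K_\theta$ and $c_\theta>0$ such that, for all $\lambda\in\Sigma_\theta$, $p\ge1$ and $j\ge0$,
\begin{equation}
|S^c(x_1,\dots,x_{2p})|\le(2p)!\,K_\theta^p\,\min(1,|\lambda|)^{p-1}M^{2pj}
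\exp\Big(-\frac{c_\theta M^jd}{1+|\lambda|}\Big).
\end{equation}
\end{theorem}

\prf
We return to the rescaled variables. Theorem 4.2 of \cite{MR}, which is also a standard outcome of the cluster and Mayer expansions, provides $\lambda_0>0$ such that the Borel sum $S^c$ obeys
\begin{equation}\label{small}
|S^c(x_1,\dots,x_{2p})|\le(2p)!\,K^p\lambda^{p-1}e^{-cd},\qquad0<\lambda\le\lambda_0 .
\end{equation}
We propagate this bound by subharmonicity, an idea which goes back to \cite{PL,DIS}.

Choose $\theta'$ with $\max(\theta,\pi/2)<\theta'<\pi$, and put
$$g(\lambda)=\frac{(1+\lambda^{-1})^{p-1}}{(2p)!\,K_1^p}\,S^c(x_1,\dots,x_{2p}).$$
Take $K_1$ large, depending on $\theta'$. Then (\ref{apriori}) gives $|g|\le1$ on $\Sigma_{\theta'}$, and (\ref{small}) gives $|g|\le e^{-cd}$ on $(0,\lambda_0]$. Consider
$$\omega(\lambda)=\frac2\pi\,\re\arcsin v,\qquad v=(\lambda_0/\lambda)^{\pi/(2\theta')} .$$
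This function is bounded and harmonic in the open sector slit along $(0,\lambda_0]$. Its boundary values are $1$ on the slit and $0$ on the two sides. The maximum principle for subharmonic functions bounded above gives $\log|g|\le-cd\,\omega$.

If $v=\sin(x+iy)$, then $\re v=\sin x\cosh y$ and $\cosh^2y\le1+|v|^2$. Hence on $\Sigma_\theta$
$$\omega\ge\frac2\pi\,\frac{\re v}{\sqrt{1+|v|^2}}\ge\frac{c_\theta}{1+|\lambda|}.$$
We conclude with $|\lambda/(1+\lambda)|\le\gamma^{-1}\min(1,|\lambda|)$.
\qed

\section{The Borel plane}

This section is independent of Lemma \ref{key}, and it treats two models together. In both we write $\phi(x)=\xi(g_x)$, where $\xi$ is the white noise on a real Hilbert space ${\cal H}$.

\begin{itemize}
\item For the slice model ${\cal H}=L^2(\R^4\times[1,M^2])$ and
$$g_x(y,\alpha)=4\pi e^{-\alpha\mu^2/2}(2\pi\alpha)^{-2}e^{-(y-x)^2/2\alpha}.$$

\item For $\phi^4_2$, with covariance $(-\nabla^2+m^2)^{-1}$, $m>0$, and interaction $\lambda\int:\!\phi^4\!:$, we take ${\cal H}=L^2(\R^2)$ and $g_x(y)=e^{-m|y-x|}/(2\pi|y-x|)$. External fields are smeared with smooth functions of compact support.
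\end{itemize}

The instanton action $\cA>0$ is defined by
\begin{equation}\label{action}
\frac1{16\cA}=\sup_{\|h\|=1}\int\langle g_x,h\rangle^4\,dx .
\end{equation}

\begin{theorem}\label{thmplane}
In both models, the Borel transforms of the infinite volume Feynman series of the pressure and of all the connected functions extend analytically to
$$\cD_\cA=\C\setminus(-\infty,-\cA].$$
The Borel transform of the pressure is singular at $-\cA$.
\end{theorem}

We first continue the Borel transform in a volume of $k$ unit cubes, at a cost $e^{Kk}$. We then show that terms which involve $k$ distinct cubes carry a factor $1/k!$ near the origin of the Borel plane. Any positive power of this factor pays for the cost.

We write $\cB$ for the Borel transform. Constants may now depend on the model and on the external fields.

\subsection{Local factorials}

Pave space with unit cubes $\Delta$. Let $\Delta_0$ be the cube at the origin and $|\Delta-\Delta'|$ the distance between centers. Let $w_\Delta$ be the operator on ${\cal H}$ which multiplies by $e^{c|\Delta-\Delta'|}$ on the cube $\Delta'$. For a polynomial in $\xi$ with symmetric kernels $f_l$, put
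$$Y=\sum_{l\le4}:\!\langle f_l,\xi^{\otimes l}\rangle\!:\ ,\qquad
\|Y\|_\Delta=\sum_{l\le4}\|w_\Delta^{\otimes l}f_l\| .$$

Let $V_\Delta$ be the interaction in $\Delta$. For small $c$, the norm $\|V_\Delta\|_\Delta$ is finite and independent of $\Delta$. For $\phi^4_2$ this holds because $\langle w_\Delta g_x,w_\Delta g_{x'}\rangle$ has only a logarithmic singularity for $x,x'\in\Delta$. The polynomial $V_\Delta$ is even, and its top kernel defines the form
$$q_\Delta(h)=\langle f_4,h^{\otimes4}\rangle=\int_\Delta\langle g_x,h\rangle^4dx\ge0 .$$
External fields have finite norm $\|\cdot\|_{\Delta_0}$. The next lemma is a form of the usual local factorial principle; compare \cite{EMS}.

\begin{lemma}\label{local}
Let $Y_1,\dots,Y_n$ be attached to cubes $\Delta_1,\dots,\Delta_n$, and let $n_\Delta$ of them be attached to $\Delta$. Then
$$\Big|\E\prod_iY_i\Big|\le K^n\prod_\Delta(n_\Delta!)^2\prod_i\|Y_i\|_{\Delta_i}.$$
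Their joint cumulant obeys the same bound with an extra factor $e^{-cd/2}$, where $d$ is the minimal length of a tree on the centers of the $\Delta_i$.
\end{lemma}

\prf
Choose a degree in each $Y_i$. The moment is a sum over pairings of legs without self-contractions, and the cumulant is the sum over the connected ones. We have $\|w_\Delta^{-1}w_{\Delta'}^{-1}\|\le e^{-c|\Delta-\Delta'|}$. By the Schwarz inequality, an amplitude is therefore at most the product of the weighted norms times $\prod_{\rm lines}e^{-c|\Delta-\Delta'|}$. For a connected pairing, half of this decay gives $e^{-cd/2}$.

To sum over pairings, give each leg in $\Delta$ a factor $n_\Delta^{-1/2}$. This costs at most $\prod n_\Delta^{2n_\Delta}\le e^{2n}\prod(n_\Delta!)^2$. Always pair next a free leg whose $n_\Delta$ is largest. The sum over its partner is at most
$$\sum_{\Delta':\,1\le n_{\Delta'}\le n_\Delta}\frac{4n_{\Delta'}}{\sqrt{n_\Delta n_{\Delta'}}}\,e^{-c|\Delta-\Delta'|/2}\le K,$$
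and there are at most $2n$ steps.
\qed

\medskip
We shall combine this lemma with the elementary bound
\begin{equation}\label{count}
\sum_{n_1+\dots+n_l=n,\ n_i\ge1}\ \prod_in_i!\le2^n(n-l+1)!\le2^n\frac{n!}{l!}.
\end{equation}
Let $X$ be a set of $k\ge1$ cubes, and let $O$ be a fixed, possibly empty, product of external fields. If $\|Y_\Delta\|_\Delta\le\epsilon$ for all $\Delta\in X$, the multinomial formula gives, for $n\ge1$,
\begin{equation}\label{moments}
\Big|\E\Big[O\Big(\sum_{\Delta\in X}Y_\Delta\Big)^n\Big]\Big|\le K(K\epsilon)^n(n!)^2\sum_{l=1}^n\frac{k^l}{l!}.
\end{equation}
Here $l$ counts the cubes which actually occur.

\subsection{Finite volume}

Put $V_X=\sum_{\Delta\in X}V_\Delta$. Let $Z^O_X$ be the formal series of $\E[Oe^{-\lambda V_X}]$, and $Z_X=Z^1_X$. Let $E\subset\cD_\cA$ be compact and star-shaped with respect to $0$. The interiors of such sets exhaust $\cD_\cA$.

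\begin{lemma}\label{volume}
$\cB Z^O_X$ extends analytically to $\cD_\cA$, and $|\cB Z^O_X|\le e^{K_Ek}$ on $E$.
\end{lemma}

\prf
\emph{Reduction to finitely many modes.} Choose an orthonormal basis of the part of ${\cal H}$ over $\Delta_0$, and translate it to the other cubes. Let $\Pi$ project on the first $L$ basis vectors of each cube at distance at most $L$ from $X$. Its rank is $D\le K_Lk$, and $\eta=\Pi\xi$ is a standard Gaussian vector in $\R^D$. Put
$$U(\eta)=\sum_{\Delta\in X}q_\Delta(\eta),\qquad W=V_X-U(\eta).$$
By (\ref{action}), $0\le U(\eta)\le|\eta|^4/(16\cA)$. We claim that for each $\epsilon>0$ one can choose $L$, independently of $X$, so that
\begin{equation}\label{Wsmall}
\|W^r\|_{L^2}\le(K_0\epsilon)^r(r!)^2e^{K_\epsilon k}\qquad\hbox{for all }r\ge0,
\end{equation}
with $K_0$ independent of $\epsilon$.

Let $V'_\Delta=\E[V_\Delta|\eta]$, whose kernels are the $\Pi^{\otimes l}f_l$. The projection $\Pi$ commutes with $w_\Delta$. For $\Delta\in X$ it dominates the corresponding projection for the single cube $\Delta$, which tends strongly to $1$ as $L\to\infty$. So for $L$ large, $\|V_\Delta-V'_\Delta\|_\Delta\le\epsilon$ for all $\Delta\in X$. By (\ref{moments}) with $n=2r$, the sum $W_1=\sum(V_\Delta-V'_\Delta)$ satisfies (\ref{Wsmall}).

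Undoing the Wick ordering, $V'_\Delta-q_\Delta(\eta)$ is a polynomial of degree at most two. Its kernels are obtained from the $\Pi^{\otimes l}f_l$ by contractions with $\Pi$. The Hilbert--Schmidt norm of $w_\Delta^{-1}\Pi w_\Delta^{-1}$ is at most $K\sqrt L$, so this polynomial is bounded by $K_L(1+\|w_\Delta^{-1}\eta\|^2)$. Since $\sum_\Delta w_\Delta^{-2}\le K$, the difference $W_2=W-W_1$ satisfies $|W_2|\le K_L(k+|\eta|^2)$. Using $x^r\le8^rr!\,e^{x/8}$ and $\E e^{|\eta|^2/4}=2^{D/2}$, we get
$$\|W_2^r\|_{L^2}\le K_L^r\,r!\,e^{K_Lk}\le\epsilon^r(r!)^2e^{K_L/\epsilon}e^{K_Lk}.$$
Together with $|W|^r\le2^r(|W_1|^r+|W_2|^r)$, this proves (\ref{Wsmall}).

\emph{Homogeneous components.} The conditional expectation $R_r(\eta)=\E[OW^r|\eta]$ is a polynomial of degree at most $N=4r+\deg O$. Let $R_{r,l}$ be its homogeneous part of degree $l$. For $1/2\le s\le1$, a comparison of Gaussian densities gives $\E|R_r(s\eta)|\le2^D\E|R_r(\eta)|$. Lagrange interpolation in $s$, at $N+1$ equally spaced points of $[1/2,1]$, then yields
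\begin{equation}\label{homog}
\sum_l\E|R_{r,l}|\le(8e)^N2^D\,\|O\|_{L^2}\|W^r\|_{L^2}.
\end{equation}

\emph{The radial integral.} Put $\beta=(D+l)/2$ and $(\beta)_n=\Gamma(\beta+n)/\Gamma(\beta)$. The norm $|\eta|$ is independent of $\hat\eta=\eta/|\eta|$, and $\E|\eta|^{l+4n}=4^n(\beta)_{2n}\E|\eta|^l$. Expanding $e^{-\lambda U}e^{-\lambda W}$ therefore gives the identity of formal series
\begin{equation}\label{radial}
\cB Z^O_X(\tau)=\sum_{r\ge0}\frac{(-\tau)^r}{(r!)^2}\sum_l
\E\Big[R_{r,l}(\eta)\,\Phi_{\beta,r}\big(16\tau U(\hat\eta)\big)\Big],
\end{equation}
where
$$\Phi_{\beta,r}(y)=\sum_{n\ge0}\frac{(\beta)_{2n}}{n!\,(r+1)_n}\Big(-\frac y4\Big)^n .$$
Comparing Taylor coefficients, we find
\begin{align*}
\Phi_{\beta,0}(y)&=\frac1\pi\int_0^\pi(1+i\sqrt y\cos\vartheta)^{-\beta}d\vartheta,\\
\Phi_{\beta,r}(y)&=r\int_0^1(1-s)^{r-1}\Phi_{\beta,0}(sy)\,ds\qquad(r\ge1).
\end{align*}
These formulas continue $\Phi_{\beta,r}$ to $\C\setminus(-\infty,-1]$, where $1+i\sqrt y\cos\vartheta$ avoids $(-\infty,0]$. They also give $|\Phi_{\beta,r}|\le\delta^{-\beta}$ on $E/\cA$, for some $\delta\in(0,1]$ which depends only on $E$.

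For $\tau\in E$ the argument $16\tau U(\hat\eta)$ lies in $E/\cA$. By (\ref{Wsmall}) and (\ref{homog}), the term of index $r$ in (\ref{radial}) is bounded by
$$K_E\,(2/\sqrt\delta)^D\,e^{K_\epsilon k}\,(K\epsilon|\tau|/\delta^2)^r .$$
We choose $\epsilon$, depending only on $E$, so that the last factor is at most $2^{-r}$. Then (\ref{radial}) converges uniformly on $E$. It provides both the continuation and the bound.
\qed

\medskip
Let $f_X$ be the formal series of $\log Z_X$, or of a given connected function in the volume $X$.

\begin{lemma}\label{logarithm}
$\cB f_X$ extends analytically to $\cD_\cA$, and $|\cB f_X|\le e^{K_Ek}$ on $E$.
\end{lemma}

\prf
For a series $F$ write $b_F=(\cB F)'$. We first check that $F=Z^O_X$ satisfies
\begin{equation}\label{expbound}
|b_F(\tau)|\le K_Ek\,e^{K_Ek|\tau|},\qquad\tau\in E .
\end{equation}
On a small fixed disk, (\ref{moments}) bounds $|b_F|$ by $K\sum_{l\ge1}(Kk)^l|\tau|^{l-1}/l!$, which suffices. Outside that disk, (\ref{expbound}) follows from Cauchy's estimate and Lemma \ref{volume}, applied to a slightly larger set.

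For series without constant term, $b_{FF'}$ is the convolution $b_F*b_{F'}$ along the segment $[0,\tau]$. If $|b|\le A_1e^{A_2|\tau|}$ on a star-shaped set, then
\begin{equation}\label{conv}
|b^{*n}(\tau)|\le A_1^n\frac{|\tau|^{n-1}}{(n-1)!}\,e^{A_2|\tau|}.
\end{equation}
Expanding in powers of $Z_X-1$, we see that $\log Z_X$ and $1/Z_X$ have analytic Borel transforms on $\cD_\cA$ and satisfy (\ref{expbound}) with a larger constant. In the same way these properties are stable under a fixed number of products. A connected function is a fixed polynomial in the quotients $Z^O_X/Z_X$. Integrating (\ref{expbound}) completes the proof.
\qed

\subsection{Infinite volume}

\noindent{\bf Proof of Theorem \ref{thmplane}}\
For a finite set $X$ of cubes put
$$\psi_X=\sum_{X'\subset X}(-1)^{|X\setminus X'|}f_{X'} .$$
This series collects the cumulants in which the cubes carrying an interaction vertex are exactly those of $X$. Order by order, the pressure is $\sum_{X\ni\Delta_0}\psi_X/|X|$ and a connected function is $\sum_X\psi_X$. The term $X=\emptyset$ is a constant.

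Let $|X|=k\ge1$, and let $d_X$ be the tree length of $X\cup\{\Delta_0\}$. For the pressure we consider only sets $X$ which contain $\Delta_0$. In $\psi_X$, a cumulant with $n_\Delta$ vertices in $\Delta$ has the weight $\prod1/n_\Delta!$. By Lemma \ref{local} and (\ref{count}), the coefficient of $\lambda^n$ is at most $K^ne^{-cd_X/2}\,n!/k!$ in modulus. So on a small fixed disk
$$|\cB\psi_X|\le K\,e^{-cd_X/2}/k!\,.$$
On the other hand, Lemma \ref{logarithm} bounds $\cB\psi_X$ by $2^ke^{Kk}$ on any given compact subset of $\cD_\cA$. The two constants theorem provides $\omega\in(0,1)$, depending on $E$ but not on $X$, such that
$$\sup_E|\cB\psi_X|\le e^{K_Ek}\,(k!)^{-\omega}\,e^{-c\omega d_X/2}.$$
By walking around a tree, we can order the cubes of $X$ along a path from $\Delta_0$ of length at most $2d_X$. Hence $\sum_{|X|=k}e^{-c\omega d_X/2}\le K_E^k$, and
$$\sum_{X\ne\emptyset}\sup_E|\cB\psi_X|\le\sum_{k\ge1}K_E^k\,(k!)^{-\omega}<\infty .$$
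This proves the analyticity on $\cD_\cA$.

It remains to exhibit the singularity, for which we use the lower bound of the Lipatov argument. Let $a_n$ be the coefficients of the pressure, and let $R\ge\cA$ be the radius of convergence of its Borel transform. In both models the covariance is pointwise positive, so all Feynman amplitudes are non-negative. The coefficients $a_n(X)$ of $\log Z_X$ therefore satisfy
$$0\le(-1)^na_n(X)\le|X|\,(-1)^na_n .$$
Thus $\cB\log Z_X$ is analytic for $|\tau|<R$. By (\ref{conv}), applied to the exponential series, so is $\cB Z_X$.

Take $\|h\|=1$ with $q=\sum_{\Delta\in X}q_\Delta(h)>0$. The function $V_X(\xi+th)$ is a polynomial in $t$ with leading term $qt^4$. On an event of probability at least $1/2$, its other coefficients and $\xi(h)$ are bounded by some constant $K'$. For large even $n$ and $t=2\sqrt n$, the Cameron--Martin formula gives
\begin{align*}
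\E V_X^n&=\E\big[V_X(\xi+th)^ne^{-t\xi(h)-t^2/2}\big]\\
&\ge\tfrac12(qt^4-4K't^3)^ne^{-K't-t^2/2}=(16q)^n(n!)^2e^{-O(\sqrt n)} .
\end{align*}
Hence $R\le1/(16q)$. Optimizing over $X$ and $h$ yields $R=\cA$. Since the $a_n$ alternate in sign, Pringsheim's theorem places a singularity at $-\cA$.
\qed

\section{Further topics}

\subsection{Vector and matrix models}

Repulsive forms are stable under sums. They are also stable under a linear substitution $\xi\mapsto L\xi$, which replaces $\cT$ by $X\mapsto L^T\cT(LXL^T)L$. Here are two more examples.

\begin{itemize}
\item The form $\sum v_{kl}\xi_k^2\xi_l^2$ is repulsive when $(v_{kl})$ is positive semidefinite with non-negative entries. One takes for $\cT X$ the diagonal matrix with entries $\sum_lv_{kl}X_{ll}$. This includes the $O(N)$ interaction.

\item The form $\Tr\,(\Phi\Phi^T)^2$ on real rectangular matrices is repulsive. One takes $\cT X=(\Tr_2X)\otimes{\bf 1}$, where $\Tr_2$ is the partial trace over the column index. The complex and Hermitian quartic matrix interactions follow by linear substitution.
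\end{itemize}

Lemma \ref{finitedim} applies to these models with an arbitrary Gaussian covariance. Their partition functions have no zero in $\cD$. By (\ref{thorin}), $|\lambda\,\partial_\lambda\log Z|\le n/(4\gamma)$, where $n$ is the number of real components.

\subsection{Coupled oscillators}

We can now give a Pad\'e theorem in several degrees of freedom, the case singled out in \cite{Sim}.

\begin{theorem}
Let $\omega$ be a positive definite $N\times N$ matrix and $v$ a repulsive quartic form on $\R^N$. Let $E_0(\lambda)$ be the ground state energy of
$$\tfrac12(-\nabla^2+|\omega x|^2)+\lambda v(x).$$
Then $(E_0(\lambda)-E_0(0))/\lambda$ is a Stieltjes function. The diagonal Pad\'e approximants of the Rayleigh--Schr\"odinger series converge to $E_0$ locally uniformly on $\cD$.
\end{theorem}

\prf
Let $\phi$ be the stationary Gaussian process with covariance $(2\omega)^{-1}e^{-|s|\omega}$. For $\lambda>0$ the Feynman--Kac formula gives
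$$E_0(\lambda)-E_0(0)=-\lim_{L\to\infty}\frac1L\log\E\exp\Big(-\lambda\int_0^Lv(\phi(s))\,ds\Big).$$
The Riemann sums of this interaction are repulsive. Beyond that fact, the treatment of the pressure in sections \ref{seccut} and \ref{secsum} uses only the continuity and the exponential decay of the covariance. Theorem \ref{thmpade} therefore holds for $f=(E_0(\lambda)-E_0(0))/\lambda$. The approximant $[n/n]$ of $E_0$ is $E_0(0)$ plus $\lambda$ times the approximant $[n-1/n]$ of $f$.
\qed

\subsection{Renormalization}

Lemma \ref{key} needs a positive quadratic part, and a divergent negative mass counterterm destroys this. Some restriction is to be expected, since $\phi^4_2$ has a phase transition at large coupling \cite{GJS}. Among our results only Theorem \ref{thmplane} concerns a field theory which needs renormalization. We have not extended it to $\phi^4_3$, whose counterterms are not linear in $\lambda$. Nor do we control the growth of the Borel transform at infinity in the left half-plane.

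\end{document}
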